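\documentclass[11pt]{amsart}
\usepackage{palatino,amsmath,amssymb}

\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dblq}{{/\!/}}
\def\PP{{\textbf P}}
\def\OO{\mathcal{O}}
\def\cM{\mathcal{M}}
\def\cL{\mathcal{L}}
\def\cV{\mathcal{V}}
\def\cX{\mathcal{X}}
\def\E{\mathcal{E}}
\def\mm{\overline{\mathcal{M}}}
\def\Sym{\mathrm{Sym}}

\begin{document}
\title{The Kodaira dimension of non-abelian Brill--Noether loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a general curve, the variety of semistable rank $2$ bundles with canonical determinant and at least $k\geq 3$ sections has terminal singularities. It is Fano for $k\leq 6$, has trivial canonical bundle for $k=7$, and is canonically polarized for $k\geq 8$. We deduce the Kodaira dimension of the universal such variety in all but finitely many cases, and we express its degree through a determinant of Laguerre polynomials.
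\end{abstract}
\maketitle

\section{Introduction}

Rank $2$ vector bundles have recently become a central tool in the birational classification of $\mm_g$. This space is of general type for $g\geq 24$ by Harris, Mumford and Eisenbud \cite{HM}, \cite{EH}, and for $g=22,23$ by Farkas, Jensen and Payne \cite{FJP}. With divisors defined by rank $2$ bundles, Farkas and Verra \cite{FV} proved that $\mm_{16}$ is uniruled, and Farkas \cite{F} proved that $\mm_{19}$ and $\mm_{20}$ are of general type. He also gave a virtual calculation in genus $21$.

Both papers are built on the loci
$$Y_k=SU_C(2,\omega,k):=\bigl\{[E]\in SU_C(2,\omega): h^0(C,E)\geq k\bigr\},$$
whose expected dimension is
$$n:=3g-3-\binom{k+1}{2}.$$
Here $SU_C(2,\omega)$ is the moduli space of semistable rank $2$ bundles with canonical determinant on a smooth complex curve $C$ of genus $g$. Its points are represented by polystable bundles, and $Y_k$ carries the reduced structure. As $C$ varies, these loci form a space $\mathcal{SU}_g(2,\omega,k)$ over $\cM_g$. Our main result concerns the birational type of this space.

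\begin{introtheorem}\label{main}
Let $g\geq 6$ and $k\geq 3$, and let $\cX$ be an irreducible component of $\mathcal{SU}_g(2,\omega,k)$ dominating $\cM_g$.
\begin{enumerate}
\item If $k\leq 6$ and $n>0$, then $\cX$ is uniruled.
\item If $k=7$, then $\kappa(\cX)\leq 3g-3$, with equality when $\mm_g$ is of general type.
\item If $k\geq 8$ and $\mm_g$ is of general type, then so is $\cX$.
\end{enumerate}
\end{introtheorem}

The hypothesis on $\mm_g$ holds for $g=19,20$ and for $g\geq 22$. The central question left open by \cite{FV} and \cite{F} is the Kodaira dimension of $\mm_{17}$ and $\mm_{18}$. \emph{We have not settled that question, and the results below are more modest than the main theorems of those papers.}

\subsection{The Brill--Noether loci of a general curve}
Theorem \ref{main} rests on a statement about a single curve. Let $\cL$ be the ample generator of $\mathrm{Pic}\bigl(SU_C(2,\omega)\bigr)$.

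\begin{introtheorem}\label{fibre}
Let $C$ be a general curve of genus $g\geq 6$, let $k\geq 3$, and assume $Y_k\neq\emptyset$. Then $Y_k$ is normal of pure dimension $n$ and has terminal singularities. Its strictly semistable points form a subset of codimension at least $2$. Moreover
$$\OO_{Y_k}(2K_{Y_k})\cong \cL^{k-7}_{|Y_k},$$
and $\omega_{Y_k}\cong \cL^{(k-7)/2}_{|Y_k}$ when $k$ is odd.
\end{introtheorem}

Thus $Y_7$ is a terminal variety of dimension $3g-31$ with trivial canonical bundle. For $k\geq 8$, every component of $Y_k$ is its own canonical model.

The first examples are Mukai's Fano threefold $Y_5$ in genus $7$ and his $K3$ surface $Y_7$ in genus $11$, see \cite{Mu}. Where $E$ is stable with exactly $k$ sections, the formula for the canonical class is the adjunction calculation underlying these examples. Its relative form for $k=9,10$ appears in \cite{F}. The use of a Petri map to compare higher rank Brill--Noether loci with generic determinantal varieties is also well established, see \cite{CMT}.

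What has to be added is the analysis at strictly semistable bundles. These cannot be avoided: once $g\geq\lceil k/2\rceil^2$, the locus $Y_k$ contains split bundles $L\oplus(\omega_C\otimes L^\vee)$. We show that near such a point $Y_k$ has a small modification with only determinantal singularities.

\subsection{The degree}
When $n=0$, the number $N_g$ of points of $Y_k$ is a rank $2$ analogue of the Castelnuovo numbers. Farkas and Verra compute several values, among them $N_{16}=11$, and raise the problem of finding a closed formula. The Lagrangian degeneracy formula and Thaddeus' intersection numbers can be combined into a single expression. Define the Laguerre polynomials $\ell_j(a,\theta)$ and their staircase determinant by
\begin{equation}\label{eq:U}
\sum_{j\geq 0}\ell_j t^j=(1-t)^{-a}\exp\Bigl(\frac{\theta t}{1-t}\Bigr),\qquad
U_k(a,\theta):=\det\bigl(\ell_{2i-j}\bigr)_{i,j=1,\ldots,k},
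\end{equation}
where $\ell_j=0$ for $j<0$. Up to normalization, the $U_k$ are the Umemura polynomials of the fifth Painlev\'e equation \cite{NY}. Let $\mathsf B\colon\mathbb Q[y]\to\mathbb Q$ be the linear map sending $y^q$ to the Bernoulli number $B_q$ for $q$ even, and to zero for $q$ odd.

\begin{introtheorem}\label{degree}
For a general curve of genus $g\geq 6$, and for $k\geq 3$ with $n\geq 0$, one has
$$\cL^n\cdot Y_k=\frac{(-1)^g\,2^{k+n}\,g!}{4^{g-1}}\ \mathsf B\,[\theta^g]\left(\int_{-\theta}^{y}(a+\theta)^n\,U_k(a,\theta)\,da-\theta^{n+1}U_k(0,\theta)\right),$$
where $[\theta^g]$ denotes the coefficient of $\theta^g$. For $n=0$ this number is $N_g$.
\end{introtheorem}

\section{The local structure of the Brill--Noether loci}

Throughout, $C$ is a general curve of genus $g\geq 6$ and $k\geq 3$. We use three known facts.

\vskip 3pt
\noindent\textbf{(A)} (Dr\'ezet--Narasimhan \cite{DN}.) The stable locus of $SU_C(2,\omega)$ is smooth, with canonical bundle $\cL^{-4}$. Let $\E$ be a family of semistable bundles on $C\times T$ with $\det\E\cong\omega_C\boxtimes\OO_T$, and let $\pi$ be the projection to $T$. Then $\cL$ pulls back to $(\det R\pi_*\E)^{-1}$.

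\vskip 3pt
\noindent\textbf{(B)} (Mukai \cite{Mu}, Bertram--Feinberg \cite{BF}.) For such a family with $T$ smooth, fix $o\in T$ and set $E:=\E_o$ and $H:=H^0(C,E)$. Near $o$ there is a morphism $A\colon T\to\Sym^2H^\vee$ with $A(o)=0$, such that $h^0(C,\E_t)$ is the corank of $A(t)$. Its differential at $o$ is the Kodaira--Spencer map followed by the dual of the Mukai--Petri map
$$\mu_E\colon\Sym^2H^0(C,E)\longrightarrow H^0(C,\Sym^2E)\cong H^1(C,\mathrm{End}_0E)^\vee.$$

\vskip 3pt
\noindent\textbf{(C)} (Teixidor \cite[Theorem 1.1]{Te}.) The map $\mu_E$ is injective for every semistable rank $2$ bundle $E$ on $C$ with canonical determinant.

\vskip 3pt
If the Kodaira--Spencer map is surjective, then $A$ is smooth at $o$ by (B) and (C). The local model for the Brill--Noether locus in $T$ is therefore the variety $\Sigma_k\subseteq\Sym^2H^\vee$ of quadratic forms of corank at least $k$.

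\begin{lemma}\label{lemma:det}
Assume $m:=\dim H\geq k$. Then $\Sigma_k$ is normal of codimension $\binom{k+1}{2}$ and has terminal singularities.
\end{lemma}

\begin{proof}
Normality and the codimension are classical \cite{Ku}. For $m=k$ the variety is a point, so let $m>k$. Denote by $\mathcal S$ and $\mathcal Q$ the tautological subbundle and quotient bundle on $G(k,H)$. The total space $\widetilde\Sigma$ of $\Sym^2\mathcal Q^\vee$ is a resolution of $\Sigma_k$.

Its exceptional locus is the prime divisor $D$ on which the induced form on $\mathcal Q$ degenerates. This divisor maps onto $\Sigma_{k+1}$, which has codimension $k+1$ in $\Sigma_k$. Writing $\xi$ for the pull-back of $c_1(\mathcal Q)$, we have $D\sim-2\xi$ and
$$K_{\widetilde\Sigma}\sim -m\xi+(m-k+1)\xi=-(k-1)\xi.$$
Hence $2K_{\widetilde\Sigma}\sim(k-1)D$. Pushing forward gives $2K_{\Sigma_k}\sim0$, and the discrepancy of $D$ is $\frac{k-1}{2}>0$.
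\end{proof}

\begin{proposition}\label{prop:stable}
The stable part $Y_k^s$ of $Y_k$ is normal and terminal of pure dimension $n$. The canonical bundle formulas of Theorem \ref{fibre} hold on $Y_k^s$.
\end{proposition}

\begin{proof}
A universal bundle exists \'etale locally on the stable locus. So the first statement follows from Lemma \ref{lemma:det} and the smoothness of $A$. The same description shows that $Y^s_{k+1}$ has codimension $k+1\geq2$ in $Y_k^s$. It therefore suffices to compute the canonical bundle of the smooth variety $Y^\circ:=Y_k^s\setminus Y_{k+1}$.

We work on the $\mu_2$-gerbe over $Y^\circ$ that parametrizes bundles together with an isomorphism $\det E\cong\omega_C$. It carries the rank $k$ bundle $\cV:=\pi_*\E$, and $R^1\pi_*\E\cong\cV^\vee$ by Serre duality. Thus $\cL\cong(\det\cV)^{-2}$. By (B) and (C), the conormal bundle of $Y^\circ$ is $\Sym^2\cV$, with determinant $(\det\cV)^{k+1}$. Adjunction gives
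$$\omega_{Y^\circ}\cong\cL^{-4}\otimes(\det\cV)^{-(k+1)}\cong(\det\cV)^{7-k}.$$
This yields $\omega_{Y^\circ}^2\cong\cL^{k-7}$, and $\omega_{Y^\circ}\cong\cL^{(k-7)/2}$ for $k$ odd. In each case both sides are pulled back from $Y^\circ$, so the isomorphism descends.
\end{proof}

\section{The strictly semistable bundles}

We fix a strictly semistable point $[E]\in Y_k$ and write
$$E=L\oplus M,\qquad M=\omega_C\otimes L^\vee,\qquad\deg L=g-1.$$
Set $r:=h^0(C,L)=h^0(C,M)$. Since $2r\geq k$, we have $r\geq2$. A general curve has no vanishing theta-null, so $L\not\cong M$. The Brill--Noether theorem gives $r^2\leq g$. Consequently
\begin{equation}\label{eq:room}
g-1-\binom{r+1}{2}\geq2.
\end{equation}
For $r=2$ this is the assumption $g\geq6$. For $r\geq3$ the left hand side is at least $\frac12(r-2)(r+1)$.

The group $G:=\mathrm{Aut}(E)/\mathbb C^*\cong\mathbb G_m$ acts on
\begin{equation}\label{eq:weights}
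H^0(C,\Sym^2E)=H^0(C,L^2)\oplus H^0(C,\omega_C)\oplus H^0(C,M^2)
\end{equation}
with weights $1,0,-1$, for a suitable choice of sign. Here the left hand side is viewed as the dual of $H^1(C,\mathrm{End}_0E)$. The two outer summands have dimension $g-1$.

Luna's slice theorem \cite{Lu} provides a smooth affine $G$-variety $T$ with a fixed point $o$, carrying a versal deformation of $E$, such that $T\dblq G\to SU_C(2,\omega)$ is \'etale. The cotangent space at $o$ is (\ref{eq:weights}), and there is a strongly \'etale equivariant map $T\to T_oT$. We thus obtain \'etale coordinates on $T$ of weights $1,0,-1$.

Let $T^{+}$ and $T^-$ be the common zero loci of the coordinates of weight $1$ and of weight $-1$ respectively. The stable bundles correspond to the points outside $T^+\cup T^-$. Put
$$Z:=\{t\in T: h^0(C,\E_t)\geq k\},\qquad Z^\pm:=Z\cap T^\pm.$$
Then $Z$ is closed and invariant, and $Z\dblq G$ is an \'etale neighbourhood of $[E]$ in $Y_k$. Any closed invariant subset of $T$ not containing $o$ can be removed by inverting an invariant function, and we do so freely. By Lemma \ref{lemma:det} we may then assume that $Z$ is irreducible, normal and terminal, of codimension $\binom{k+1}{2}$ in $T$.

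\begin{lemma}\label{lemma:codim}
After shrinking $T$, both $Z^+$ and $Z^-$ have codimension at least $2$ in $Z$.
\end{lemma}

\begin{proof}
The differentials at $o$ of the entries of $A$ span $\mathrm{Im}(\mu_E)$. This is a graded subspace of (\ref{eq:weights}). Its part of weight $1$ is the image of $\Sym^2H^0(C,L)$, of dimension $\binom{r+1}{2}$.

By (\ref{eq:room}), we can choose two coordinates $z_1,z_2$ of weight $1$ whose differentials are independent modulo $\mathrm{Im}(\mu_E)$. The morphism
$$(A,z_1,z_2)\colon T\longrightarrow\Sym^2H^\vee\times\mathbb A^2,$$
defined near $o$, is then smooth at $o$. Locally $Z$ is the inverse image of $\Sigma_k\times\mathbb A^2$, while $Z^+$ lies in the inverse image of $\Sigma_k\times\{0\}$. So every component of $Z^+$ through $o$ has codimension at least $2$ in $Z$, and we remove the others. The same argument applies to $Z^-$.
\end{proof}

\begin{proposition}\label{prop:small}
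There is a projective birational morphism $\nu\colon\widetilde Z\to Z\dblq G$ from a terminal variety, which is an isomorphism over the stable locus. The inverse image of the strictly semistable locus has codimension at least $2$ in $\widetilde Z$.
\end{proposition}

\begin{proof}
We grade $\OO(Z)$ by weights and vary the linearization, as in \cite{Th2}:
$$\widetilde Z:=\mathrm{Proj}\bigoplus_{j\geq0}\OO(Z)_j=(Z\setminus Z^+)/G.$$
This variety is projective over $\mathrm{Spec}\,\OO(Z)_0=Z\dblq G$. At every point of $Z\setminus Z^+$ some function of weight exactly $1$ is invertible. Hence $Z\setminus Z^+\to\widetilde Z$ is a Zariski locally trivial $\mathbb G_m$-bundle, and $\widetilde Z$ is terminal because $Z$ is.

The open subset $\bigl(Z\setminus(Z^+\cup Z^-)\bigr)/G$ maps isomorphically onto the stable locus. Its complement is $(Z^-\setminus Z^+)/G$, which has codimension at least $2$ by Lemma \ref{lemma:codim}.
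\end{proof}

\noindent\emph{Proof of Theorem \ref{fibre}.}
A quotient of a normal variety is normal, so $Y_k$ is normal at its strictly semistable points as well. Since $\nu$ is surjective, these points have codimension at least $2$. In particular $Y_k$ has pure dimension $n$.

The isomorphisms of Proposition \ref{prop:stable} are between reflexive sheaves, so they extend to all of $Y_k$. Thus $2K_{Y_k}$ is Cartier.

As $\nu$ contracts no divisor, we have $K_{\widetilde Z}=\nu^*K_{Z\dblq G}$. Every exceptional divisor over $Z\dblq G$ is therefore exceptional over $\widetilde Z$, with the same discrepancy. This discrepancy is positive, since $\widetilde Z$ is terminal. \hfill$\Box$

\section{The degree of the Brill--Noether loci}

We recall the intersection theory of the Hecke correspondence from \cite{Mu} and \cite{LNP}, with the normalizations of \cite[\S4]{FV}. Fix $p\in C$. The Hecke correspondence is a $\PP^1$-bundle $\PP\to SU_C(2,\omega_C(p))$, equipped with a morphism $\rho\colon\PP\to SU_C(2,\omega)$.

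Let $\alpha,\beta,\gamma$ be the Newstead classes, of codimensions $1,2,3$. The class $h=\rho^*c_1(\cL)$ satisfies
\begin{equation}\label{eq:h}
(2h-\alpha)^2=\beta.
\end{equation}
Over the stable locus, the fibres of $\rho$ are rational curves of $\alpha$-degree $2$.

Let $c(t)$ be the power series defined by $c(0)=1$ and
\begin{equation}\label{eq:ode}
\Bigl(1-\frac{\beta t^2}{4}\Bigr)^2c'(t)=\Bigl(h-\Bigl(\frac{\beta h}{4}+\frac\gamma2\Bigr)t^2\Bigr)c(t).
\end{equation}
Write $1+c(t)=\sum c_jt^j$, so that $c_0=2$. Equation (\ref{eq:ode}) is the generating function form of the recursion for the $c_j$ in the cited papers. The Lagrangian degeneracy locus $B_\PP(k)\subseteq\PP$, on which $h^0(C,E)\geq k$, has virtual class $\det(c_{2i-j})_{i,j=1,\ldots,k}$.

Finally, for $m+2l+3j=3g-3$ and $q:=m+j+1-g$, Thaddeus' formula \cite{Th1} reads
\begin{equation}\label{eq:thaddeus}
\int\alpha^m\beta^l\gamma^j=(-1)^{g-j}\frac{g!\,m!}{(g-j)!\,q!}\,2^{2g-2-j}(2^q-2)B_q.
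\end{equation}
The integral vanishes for $q<0$.

\begin{lemma}\label{lemma:laguerre}
After the substitution $\beta=4$, $\gamma=-8\theta$, $h=2(a+\theta)$, one has
$$\det(c_{2i-j})=2^kU_k(a,\theta).$$
\end{lemma}

\begin{proof}
The solution of (\ref{eq:ode}) is $c=u^2$, where
$$u(t):=\Bigl(\frac{1+t}{1-t}\Bigr)^{a/2}\exp\Bigl(\frac{\theta t}{1-t^2}\Bigr).$$
If a series $\sum f_jt^j$ is multiplied by an even series $e(t)$, the matrix $(f_{2i-j})$ is multiplied by a triangular matrix with diagonal entries $e(0)$.

Since $u(-t)=u(t)^{-1}$, we have $1+c(t)=u(t)\bigl(u(t)+u(-t)\bigr)$, and the second factor is even with constant term $2$. On the other hand, the series in (\ref{eq:U}) is $u(t)$ times
$$(1-t^2)^{-a/2}\exp\Bigl(\frac{\theta t^2}{1-t^2}\Bigr),$$
which is even with constant term $1$. The lemma follows.
\end{proof}

\noindent\emph{Proof of Theorem \ref{degree}.}
We proceed in three steps.

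\vskip 4pt
\noindent\textbf{(i)} \emph{Reduction to an integral.} Up to a $\mu_2$-gerbe, $\PP$ is open in a $\PP^1$-bundle over the stack of semistable bundles. So the local models of Sections 2 and 3 apply to $B_\PP(k)$. They show that it is reduced of the expected dimension, and that the stable bundles are dense in it. Hence
$$\cL^n\cdot Y_k=\frac12\int_\PP\alpha\,h^n\det(c_{2i-j}).$$

A weighted homogeneous polynomial of known degree is determined by its specialization at $\beta=4$, which we make from now on. Put $x:=\alpha/4$, $y:=h/2$, $\theta:=-\gamma/8$ and
$$P(y,\theta):=2^{k+n}y^nU_k(y-\theta,\theta)=\sum_{j=0}^{g-1}P_j(y)\theta^j.$$
By Lemma \ref{lemma:laguerre}, $P$ is the specialization of $h^n\det(c_{2i-j})$. That class has codimension $3g-3$ and $\gamma$ has codimension $3$, which explains the bound $j\leq g-1$.

The roots of (\ref{eq:h}) are $y=x\pm\frac12$. Push-forward along $\PP\to SU_C(2,\omega_C(p))$ is the divided difference with respect to $h$. It therefore equals $\frac12\Delta$, where
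$$(\Delta f)(x):=f(x+\tfrac12)-f(x-\tfrac12).$$
Writing $I$ for the integral of the corresponding homogeneous class, we obtain
$$\cL^n\cdot Y_k=I(x\,\Delta P).$$

\vskip 4pt
\noindent\textbf{(ii)} \emph{The functional $I$.} Let $\mathsf b$ be the linear map sending $x^q$ to the value $B_q(\frac12)=(2^{1-q}-1)B_q$ of the $q$-th Bernoulli polynomial. Dividing (\ref{eq:thaddeus}) by $4^{m+l}(-8)^j$ gives
\begin{equation}\label{eq:I}
I\bigl(f(x)\theta^j\bigr)=(-4)^{1-g}\frac{g!}{(g-j)!}\ \mathsf b\bigl(f^{(g-1-j)}\bigr).
\end{equation}
One has $\mathsf b\bigl((x+\frac12)^q\bigr)=B_q(1)$ and $\mathsf b\bigl((x-\frac12)^q\bigr)=B_q(0)$. Therefore
$$\mathsf b(\Delta f)=f'(0),\qquad\tfrac12\,\mathsf b\bigl(f(x+\tfrac12)+f(x-\tfrac12)\bigr)=\mathsf B(f).$$
Since $x\Delta f=\Delta(yf)-\frac12\bigl(f(x+\frac12)+f(x-\frac12)\bigr)$, it follows that $\mathsf b(x\Delta f)=f(0)-\mathsf B(f)$. The Leibniz rule then gives, for every $d\geq0$,
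\begin{equation}\label{eq:leibniz}
\mathsf b\bigl((x\Delta f)^{(d)}\bigr)=(d+1)f^{(d)}(0)-\mathsf B\bigl(f^{(d)}\bigr).
\end{equation}

\vskip 4pt
\noindent\textbf{(iii)} \emph{Summation.} We apply (\ref{eq:I}) and (\ref{eq:leibniz}) with $d=g-1-j$ and find
$$\cL^n\cdot Y_k=(-4)^{1-g}g!\left(\sum_{j=0}^{g-1}\frac{P_j^{(g-1-j)}(0)}{(g-1-j)!}-\mathsf B\sum_{j=0}^{g-1}\frac{P_j^{(g-1-j)}(y)}{(g-j)!}\right).$$
By Taylor's formula, the first sum equals
$$[\theta^{g-1}]P(\theta,\theta)=2^{k+n}[\theta^g]\,\theta^{n+1}U_k(0,\theta),$$
and the second equals
$$[\theta^g]\int_0^{y+\theta}P(z,\theta)\,dz=2^{k+n}[\theta^g]\int_{-\theta}^y(a+\theta)^nU_k(a,\theta)\,da.$$
Substituting these two expressions completes the proof. \hfill$\Box$

\begin{remark}
The normalizations can be checked in low genus, outside the range of the theorem. For $k=0$, with $U_0=1$, the formula gives $1$ when $g=2$ and $4$ when $g=3$. These are the degrees of $\PP^3$ and of the Coble quartic. For $g=k=3$ one has
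$$45\,U_3=(a+\theta)^6-5(a+\theta)^3(a+3\theta)+4a^2+24a\theta.$$
The formula then gives
$$-\tfrac{3}{45}\bigl(5B_4-25B_2+\tfrac43-12\bigr)=1.$$
This counts the restriction of $T_{\PP^2}(-1)$ to a plane quartic.
\end{remark}

\section{The proof of Theorem \ref{main}}

The general fibre of $\cX\to\cM_g$ is a union of components of $Y_k$. We choose a smooth projective model $X$ of $\cX$, together with a morphism $f\colon X\to M'$ with connected fibres. Here $M'$ is a smooth projective variety generically finite over $\mm_g$, obtained from the Stein factorization. A general fibre $F$ of $f$ is birational to a component $Y$ of $Y_k$.

\vskip 3pt
Suppose that $k\leq6$ and $n>0$. By Theorem \ref{fibre}, the variety $Y$ is terminal and $-K_Y$ is ample. A general complete intersection curve in $Y$ avoids the singular locus and has negative canonical degree. Hence $Y$ is uniruled by \cite{MM}, and so is $\cX$.

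\vskip 3pt
Suppose now that $k\geq7$. Since $Y$ is terminal, its pluricanonical forms extend to any resolution. Theorem \ref{fibre} thus gives
$$\kappa(F)=0\ \text{ for }k=7,\qquad\kappa(F)=n\ \text{ for }k\geq8.$$
The easy addition formula yields $\kappa(X)\leq\kappa(F)+3g-3$, which is the inequality in (2).

If $\mm_g$ is of general type, then so is $M'$. Viehweg \cite[Theorem III]{Vi} proved that $\kappa(X)=\kappa(F)+\dim M'$ for a fibre space whose base is of general type. Therefore $\kappa(\cX)=3g-3$ when $k=7$, and $\kappa(\cX)=3g-3+n=\dim\cX$ when $k\geq8$. \hfill$\Box$

\end{document}
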